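\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}

\title{The primes dividing the exponent of a universal Prym--Tyurin construction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14H40, 14K10, 14C25, 14N20}
\keywords{Prym--Tyurin variety, minimal class, hyperplane arrangement}

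\begin{document}

\begin{abstract}
We consider Prym--Tyurin presentations of the generic principally polarized abelian variety of dimension $g$ that are defined after adding a level structure of arbitrary order. For $g\ge6$ we prove that their exponent is divisible by every prime $p\le g-2$, and also by $p=g-1$ if this is a prime larger than $1270$. No prime $p\ge g$ is forced, so the unavoidable primes are determined for all but finitely many $g$. We prove the corresponding result for minimal classes of any codimension. The obstruction is a vector field, tangent to a hyperplane arrangement, that lifts Frobenius to characteristic zero. For presentations that exist only on a branched cover of the moduli space, we obtain divisibility only for the product of the exponent and the degree of the cover.
\end{abstract}

\maketitle

\section{Introduction}

A principally polarized abelian variety (ppav) $(A,\Theta)$ of dimension $g$ is a \emph{Prym--Tyurin variety of exponent $m$} if it embeds in a Jacobian $JC$ so that the polarization of $JC$ restricts to $m\Theta$. Write $\theta_k=[\Theta]^k/k!\in H^{2k}(A,\Z)$. The Abel--Prym map $C\to A$ of such a presentation has class $m\theta_{g-1}$ \cite[12.2.2]{BL}. The general ppav has exponent $1$ for $g\le3$, exponent $2$ for $g=4,5$, and exponent $6$ for $g=6$ by a theorem of Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO}. In any dimension, Welters' complete intersection curves have exponent $2^{g-1}(g-1)!$ \cite{We}, \cite[\S12.2]{BL}. Special families of much smaller exponent come from coverings of curves, as in the recent construction of Valdebenito Sep\'ulveda \cite{Va}. One would like to know how much of Welters' exponent is really needed for the general ppav.

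Engel, de Gaay Fortman and Schreieder proved that the exponent of a very general ppav is even for $g\ge4$ \cite{EGFS1} and divisible by $6$ for $g\ge6$ \cite{EGFS3}. Engel and Schreieder \cite{ES} then proved that it is divisible by every prime $p\le g/2$. Welters' exponent, on the other hand, involves all primes $p<g$.

In this paper we treat the primes between $g/2$ and $g$ for constructions that are defined over a level cover of the moduli space. For $n\ge3$, let $\cX_g(n)\to\cA_g(n)$ be the universal ppav with level $n$ structure. We call $m\theta_k$ \emph{universally algebraic} if, for some $n$, it is the restriction to the fibers of the class of an algebraic cycle on $\cX_g(n)$. Such integers $m$ form an ideal, and we denote its positive generator by $U_k(g)$. It divides $k!$. Since $n$ is arbitrary, the definition allows every cycle made from theta functions with rational characteristics, torsion points and isogenies.

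Our main result is the following.

\begin{theorem}\label{thm:main}
Let $g\ge6$ and $1\le k<g$. A prime $p$ divides $U_k(g)$ if and only if $p\le k$, with the possible exception of the finitely many cases $p=k=g-1<1270$.
\end{theorem}

For instance, the prime $5$ appears for curves in dimension $7$, and the prime $7$ in dimension $9$. For every $g>1270$ the theorem has no exceptions.

A family of Prym--Tyurin varieties of exponent $m$ over an irreducible variety $T$, given together with its Abel--Prym maps and a level $n$ structure, defines a \emph{Prym--Tyurin map} $T\to\cA_g(n)$. Our second result restricts the maps that dominate the moduli space.

\begin{theorem}\label{thm:maps}
Let $g\ge6$, and let $\rho:T\to\cA_g(n)$ be a dominant, generically finite Prym--Tyurin map of exponent $m$. Let $p$ be a prime with $p\le g-2$ or $1270<p=g-1$. Then $p$ divides $m\cdot\deg\rho$. If $\rho$ is birational to an unbranched covering of $\cA_g(n)$, then $p$ divides $m$.
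\end{theorem}

These results fall short of the corresponding statement for a single very general complex ppav. A curve on such a variety may spread out only over a branched cover of degree divisible by $p$, and then Theorem \ref{thm:maps} says nothing about its class. The theorems of \cite{EGFS1,EGFS3,ES} do allow such covers. Their reduction to combinatorics concerns regular matroids, and we have not extended it to branched covers for the non-regular matroids used here.

The proof starts from the strategy of \cite{EGFS1}. We take from there and from \cite{EGFS2} the degenerations attached to shifted hyperplane arrangements, the balancing equations \eqref{eq:solution}, and the idea of lowering the level of a solution. We use these for arrangements that need only be unimodular at $p$. We then show that a cycle of class prime to $p$ lifts the classical Frobenius vector field $\sum y_i^p\,\partial/\partial y_i$ to a vector field in characteristic zero that is tangent to the arrangement. Finally, we construct arrangements without such a lift. They consist of five or eight hyperplanes together with almost all $\F_p$--rational members of a pencil. The pencil reduces the problem, which has degree $p$, to a question about one linear or quadratic form. For $p=2,3$ we use a combinatorial theorem of \cite{ES} instead.

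Section \ref{sec:prelim} contains the background on arrangements and on Mumford's construction. In Section \ref{sec:fields} we attach a vector field to a universal cycle. Section \ref{sec:pencils} constructs the two families of arrangements, and Section \ref{sec:exponents} deduces the theorems above.

\section{Preliminaries}\label{sec:prelim}

Varieties are defined over $\C$. We fix a prime $p$ and put $R=\Z_{(p)}$.

\subsection{Arrangements and logarithmic vector fields}\label{ss:arr}

Let $Y$ be a free $R$--module of rank $\ell$, and let $(y_s)_{s\in S}$ be a finite family of linear forms that generates $Y^*$. Assume that each $y_s$ is a rational linear combination of the others. We say that the family is a \emph{$p$--regular arrangement} if the determinant of any $\ell$ of the forms is either zero or a unit of $R$. Its \emph{corank} is $g=|S|-\ell$.

The forms embed $Y$ in $R^S$ as a direct summand. Let $w_s$ be the image of the basis vector $e_s$ in $R^S/Y\simeq R^g$. Then $w_s\ne0$ and
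\begin{equation}\label{eq:Y}
Y=\Bigl\{y\in R^S:\ \sum_s y_sw_s=0\Bigr\}.
\end{equation}
The maximal minors of $(w_s)$ agree, up to units, with the complementary maximal minors of $(y_s)$. So they too are zero or units, and in particular $w_s\not\equiv0\pmod p$. After rescaling the $y_s$ by units, we may assume that every $w_s$ is a primitive vector of $N=\Z^g$. Put $M=\operatorname{Hom}(N,\Z)$. We regard $M$ as a subgroup of $\Z^S$ through $\lambda\mapsto(\langle\lambda,w_s\rangle)_s$.

A \emph{logarithmic vector field of degree $p$} is a homogeneous polynomial map $\delta:Y\to Y$ of degree $p$, with coefficients in $R$, such that $y_s$ divides $y_s\circ\delta$ for every $s$ (see \cite[Chapter 4]{OT}). We say that $\delta$ \emph{lifts $m$ times Frobenius} if
$$
y\circ\delta\equiv m\,y^p\pmod p\qquad\text{for all }y\in Y^*,
$$
as polynomials. Neither notion changes when the $y_s$ are rescaled by units.

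\subsection{The Mumford degeneration of an arrangement}\label{ss:mumford}

Fix a $p$--regular arrangement of corank $g\ge2$ and an integer $n\ge3$. For $\sigma_s$ in the upper half plane, put
$$
\tau=\sum_s\sigma_s\,w_s\otimes w_s,\qquad q_s=e^{2\pi i\sigma_s/n}.
$$
The ppavs $(N\otimes\C)/(N+\tau M)$ form a family $X^\circ\to(\Delta^*)^S$ with coordinates $q_s$ on the base. Its monodromy is trivial modulo $n$, so it is pulled back from $\cX_g(n)\to\cA_g(n)$. It is the quotient of $(N\otimes\C^*)\times(\Delta^*)^S$ by $M$, where $\lambda$ acts on the cocharacter lattice $N\oplus\Z^S$ by
$$
(x,c)\longmapsto\Bigl(x+n\sum_s c_s\langle\lambda,w_s\rangle w_s,\ c\Bigr).
$$

Choose a general $\zeta\in\R^S$, and consider the affine functions $h_s(\mu)=\langle\mu,w_s\rangle+\zeta_s$ on $M\otimes\R$. Here general means that, for every $\mu$, the vectors $w_s$ with $h_s(\mu)\in\Z$ are linearly independent. For $j\in\Z$ put $\rho_{s,j}=(jw_s,e_s)$. To each $\mu$ attach the cone generated by all $\rho_{s,j}$ with $j\le h_s(\mu)\le j+1$.

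These cones and their faces form a fan. Indeed, up to the sign of the first coordinate it is the normal fan of $\{(\mu,\eta):\eta_s\ge\phi(h_s(\mu))\text{ for all }s\}$, where $\phi$ is a convex function with slope $j$ on $[j,j+1]$. The fan is $M$--invariant and has finitely many orbits of cones. Its support consists of the $(x,c)$ with $c\ge0$ and $x$ in the span of $\{w_s:c_s>0\}$.

Let $\widetilde X$ be the part of the associated toric variety that lies over $\Delta^S$. By Mumford's construction \cite{Mu}, \cite[\S3]{EGFS2}, for a small disc $\Delta$ the group $M$ acts freely and properly discontinuously on $\widetilde X$, and
$$
X=\widetilde X/M\longrightarrow\Delta^S
$$
is a proper extension of $X^\circ$. Denote by $D_{s,j}\subset\widetilde X$ the divisor of the ray $\rho_{s,j}$. The following properties can be read from the fan.

\begin{enumerate}
\item[(M1)] Each maximal cone is simplicial, and its index is the absolute value of a nonzero maximal minor of $(w_s)$. Thus $\widetilde X$ and $X$ have only quotient singularities by groups of order prime to $p$, and they satisfy Poincar\'e duality with coefficients in $R$.
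\item[(M2)] We have $\lambda D_{s,j}=D_{s,j+n\langle\lambda,w_s\rangle}$, and $D_{s,j}\cap D_{s,j'}=\emptyset$ if $|j-j'|\ge2$.
\item[(M3)] For $a\in\Z^S$, the intersection $\bigcap_sD_{s,a_s}$ is compact. It is empty outside finitely many cosets of $nM$.
\item[(M4)] We have $\operatorname{div}q_s=\sum_jD_{s,j}$. The character $\chi^\lambda$ of $N\otimes\C^*$ given by $\lambda\in M$ has divisor $\sum_{s,j}j\langle\lambda,w_s\rangle D_{s,j}$.
\end{enumerate}

\section{Vector fields coming from universal cycles}\label{sec:fields}

In this section we keep the notation of \S\ref{ss:mumford}. We assume that some cycle on $\cX_g(n)$ has class $m\theta_{g-1}$ on the fibers.

\begin{lemma}\label{lem:extend}
There is a class $z\in H^{2g-2}(X,R)$ that restricts to $m\theta_{g-1}$ on the fibers of $X^\circ$.
\end{lemma}

\begin{proof}
Embed $\cX_g(n)$ in a projective space by Jacobi forms of a common weight and a common index $\kappa>0$. By the Koecher principle \cite{Zi}, such a form has a Fourier expansion
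$$
\sum_{T,r}c(T,r)\,e^{2\pi i\operatorname{tr}(T\tau)/n}\chi^r,
$$
in which $4\kappa T/n-r\otimes r$ is positive semidefinite. On $\widetilde X$ the term $(T,r)$ is a multiple of $\chi^r\prod_sq_s^{T(w_s,w_s)}$. Writing $i_s=\langle r,w_s\rangle$, its order along $D_{s,j}$ is
$$
T(w_s,w_s)+ji_s\ \ge\ \frac{n}{4\kappa}\,i_s^2+ji_s\ \ge\ -\frac{\kappa j^2}{n}.
$$
This bound does not depend on $(T,r)$, so the form extends meromorphically to $\widetilde X$. Hence $X^\circ\to\cX_g(n)$ extends to a meromorphic map from $X$ to a smooth projective compactification $\overline\cX$.

Choose a proper modification $\pi:X'\to X$ that is an isomorphism over $X^\circ$, such that $X'$ is smooth and the map $\varphi:X'\to\overline\cX$ is holomorphic. Let $\bar z$ be the class of the closure of the cycle in $\overline\cX$. The Gysin map $\pi_*$ is defined over $R$ by (M1), and $z=\pi_*\varphi^*\bar z$ has the required restriction.
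\end{proof}

For $a\in\Z^S$ and $s\in S$, define
$$
\nu(a,s)=\int_{\widetilde X}z\cdot[D_{s,a_s+1}]\cdot\prod_{t\in S}[D_{t,a_t}]\ \in R .
$$
The product has compact support by (M3). The number $\nu(a,s)$ depends only on $a$ modulo $nM$, and it vanishes outside finitely many cosets.

\begin{lemma}\label{lem:balance}
For every $a\in\Z^S$ we have $\sum_s\bigl(\nu(a,s)-\nu(a-e_s,s)\bigr)w_s=0$.
\end{lemma}

\begin{proof}
Let $\lambda\in M$. By (M4), the divisor $\sum_{s,j}(j-a_s)\langle\lambda,w_s\rangle D_{s,j}$ is principal. Multiply its class by $z\prod_t[D_{t,a_t}]$ and integrate. By (M2), only the terms with $j=a_s\pm1$ contribute. They give $\langle\lambda,w_s\rangle\nu(a,s)$ and $-\langle\lambda,w_s\rangle\nu(a-e_s,s)$. Since $\lambda$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:weight}
There is a sign $\varepsilon$, independent of $s$, such that
$$
\sum_{\substack{a\in\Z^S/nM\\ a_s\equiv-1\ (\mathrm{mod}\ n)}}\nu(a,s)=\varepsilon m .
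$$
\end{lemma}

\begin{proof}
Let $D,D'\subset X$ be the images of $D_{s,-1}$ and $D_{s,0}$. Since $n\ge3$ and $w_s$ is primitive, (M2) and (M4) show that the left hand side is
$$
\int_Xz\cdot[D]\cdot[D']\cdot\prod_{t\ne s}[\operatorname{div}(q_t-c_t)]
$$
for $c_t=0$. By properness, this integral does not depend on the $c_t\in\Delta$. Take all $c_t$ nonzero. Over the disc $\{q_t=c_t \text{ for } t\ne s\}$ the family is semistable, and its central fiber is a cycle of $n$ components. The integral equals $\int_Ez$, where $E$ is the double locus cut out by $D$ and $D'$. This is a connected compact manifold of complex dimension $g-1$.

Let $A$ be a nearby smooth fiber, so that $H_1(A,\Z)=N\oplus M$. Let $\Sigma\subset A$ be the real hypersurface that collapses onto $E$ under the Clemens retraction \cite{Cl}, cooriented from $D$ towards $D'$. The map $\Sigma\to E$ is a circle bundle. Its fiber has class $w_s\in N$, because $\rho_{s,0}-\rho_{s,-1}=(w_s,0)$. The restriction $z|_\Sigma$ is pulled back from $E$, and therefore
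$$
z\cap[\Sigma]=\pm\Bigl(\int_Ez\Bigr)w_s\quad\text{in }H_1(A,R).
$$

On the other hand, loops in $N$ have intersection number zero with $\Sigma$, and by (M2) a loop $\lambda\in M$ has intersection number $\langle\lambda,w_s\rangle$. The class $\theta_{g-1}$ is Poincar\'e dual to $\sum_i n_i\wedge\lambda_i$, for dual bases $(n_i)$ of $N$ and $(\lambda_i)$ of $M$. Hence $z\cap[\Sigma]=\pm m\,w_s$. Both signs depend only on the orientation conventions, which are the same for every $s$.
\end{proof}

Let $t_s=[e_s]$ in the group ring $R[\Z^S/M]$. For an element $b$ of this ring, let $b(1)$ be the sum of its coefficients.

\begin{proposition}\label{prop:solution}
There are elements $b_s\in R[\Z^S/M]$ such that
\begin{equation}\label{eq:solution}
\sum_s(t_s-1)\,b_s\otimes w_s=0,\qquad b_s(1)=m\ \text{ for all }s .
\end{equation}
\end{proposition}

\begin{proof}
Taking $\lfloor a_t/n\rfloor$ in each coordinate defines a map $f:\Z^S/nM\to\Z^S/M$. Multiply the identity of Lemma \ref{lem:balance} by $[f(a)]$ and sum over $a\in\Z^S/nM$. We obtain
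$$
\sum_s\sum_a\nu(a,s)\bigl([f(a+e_s)]-[f(a)]\bigr)\otimes w_s=0 .
$$
The difference in parentheses equals $(t_s-1)[f(a)]$ if $a_s\equiv-1\pmod n$, and it is zero otherwise. By Lemma \ref{lem:weight}, the elements $b_s=\varepsilon\sum_{a_s\equiv-1}\nu(a,s)[f(a)]$ satisfy \eqref{eq:solution}.
\end{proof}

The level $n$ has disappeared from \eqref{eq:solution}. This gives a criterion that is uniform in the level.

\begin{theorem}\label{thm:lift}
If $m\theta_{g-1}$ is universally algebraic, then every $p$--regular arrangement of corank $g$ has a logarithmic vector field of degree $p$ that lifts $m$ times Frobenius.
\end{theorem}

\begin{proof}
For $a\in\Z^S$ put $y_a=\sum_sa_sy_s\in Y^*$. By \eqref{eq:Y}, this form depends only on $a$ modulo $M$. Write $b_s=\sum_ab_{s,a}[a]$, and set
$$
\delta_s=\sum_ab_{s,a}\bigl((y_a+y_s)^p-y_a^p\bigr).
$$
Applying the $R$--linear map $[a]\mapsto y_a^p$ to \eqref{eq:solution} gives $\sum_s\delta_sw_s=0$. So $\delta=(\delta_s)_s$ takes values in $Y$, and $y_s\circ\delta=\delta_s$. This polynomial is divisible by $y_s$, and it is congruent to $b_s(1)y_s^p=my_s^p$ modulo $p$. Since the $y_s$ generate $Y^*$, the theorem follows.
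\end{proof}

\section{Arrangements coming from pencils}\label{sec:pencils}

We now look for $p$--regular arrangements of small corank on which Frobenius does not lift.

\subsection{The pencil construction}

Consider a $4\times r$ matrix over $R$, with $r\ge5$. Let $Y\subset R^r$ be the kernel of its first two rows. Let $y_1,\dots,y_r$ be the coordinates, and let $u,v$ be the linear forms given by the third and fourth rows. A \emph{circuit} is a primitive vector $x\in Y$ of minimal support, considered up to units. Its \emph{slope} is $u(x)/v(x)\in\Q\cup\{\infty\}$. Fix a subset $\Omega\subset\F_p$, and assume the following.

\begin{enumerate}
\item[(P1)] In the submatrix formed by the first two rows, no column is zero and each $2\times2$ minor is zero or a unit.
\item[(P2)] Each $4\times4$ minor of the matrix is a unit.
\item[(P3)] Two circuits whose slopes reduce to the same element of $\Omega$ have the same slope.
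\end{enumerate}

By (P2), no circuit has $u(x)\equiv v(x)\equiv0\pmod p$, so the slopes and their reductions are well defined. In our examples the first two rows have rank $2$ modulo $p$ on any four columns. In that situation (P2) holds as soon as any four columns support two circuits with different reduced slopes.

For each $\omega\in\Omega$ choose a lift $\tilde\omega\in R$. If some circuit has reduced slope $\omega$, we take $\tilde\omega$ to be its slope, which is unambiguous by (P3).

\begin{lemma}\label{lem:regular}
The forms $y_1,\dots,y_r$ and $u-\tilde\omega v$, for $\omega\in\Omega$, are a $p$--regular arrangement on $Y$ of corank $|\Omega|+2$.
\end{lemma}

\begin{proof}
The module $Y$ has rank $r-2$, which gives the corank. By (P1), each form is a combination of the others. Choose $r-2$ of the forms, of which $j$ belong to the pencil. If $j\ge3$, their determinant is zero. Otherwise, let $I$ be the set of the $j+2$ indices $i$ for which $y_i$ was not chosen.

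If $j=0$ or $j=2$, the determinant is a unit times the minor on the columns $I$ considered in (P1) or (P2), respectively. Let $j=1$. The determinant is zero if the first two rows have rank less than $2$ on $I$. If they have rank $2$, it is a unit times $(u-\tilde\omega v)(x)$, where $x$ is the circuit supported in $I$. This is zero if the reduced slope of $x$ is $\omega$, and it is a unit otherwise.
\end{proof}

\begin{lemma}\label{lem:Q}
Suppose that this arrangement has a logarithmic vector field $\delta$ of degree $p$ that lifts $m$ times Frobenius. Then there is a form $Q$ on $Y$, of degree $p+1-|\Omega|$ and with coefficients in $R$, such that
$$
Q\equiv m\,v\prod_{\omega\in\F_p\setminus\Omega}(u-\omega v)\pmod p
$$
and such that the following holds for each circuit $x$ whose reduced slope is not in $\Omega$.
\begin{enumerate}
\item[(a)] $Q(x)=0$.
\item[(b)] Suppose that $x$ is supported on two columns, and that no further column is proportional to them in the first two rows. Then the differential $dQ_x$ is a rational multiple of $v(x)u-u(x)v$.
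\end{enumerate}
\end{lemma}

\begin{proof}
Put $F=v\cdot(u\circ\delta)-u\cdot(v\circ\delta)$. This polynomial does not change if $u$ is replaced by $u-\tilde\omega v$. Since $\delta$ is logarithmic, $F$ is divisible by each $u-\tilde\omega v$. Hence $F=PQ$, where $P=\prod_{\omega\in\Omega}(u-\tilde\omega v)$ and $Q$ has coefficients in $R$. The congruence for $Q$ follows from
$$
F\equiv m(vu^p-uv^p)=m\,v\prod_{\omega\in\F_p}(u-\omega v)\pmod p.
$$

For $x$ as in the statement, $P(x)\ne0$. The line spanned by $x$ is an intersection of coordinate hyperplanes, so $\delta(x)$ is proportional to $x$. Thus $F(x)=0$, which proves (a).

In case (b), the $r-2$ coordinates $y_l$ that vanish at $x$ span the space of all linear forms vanishing at $x$, which has dimension $r-3$. They satisfy a single linear relation, and by assumption all its coefficients are nonzero. Writing $y_l\circ\delta=y_lH_l$, we get $d(y_l\circ\delta)_x=H_l(x)y_l$. These differentials satisfy the same relation, so the numbers $H_l(x)$ are all equal. Consequently $d(L\circ\delta)_x$ is proportional to $L$ for every linear form $L$ that vanishes at $x$.

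Take $L=v(x)u-u(x)v$, and choose $L'$ in the span of $u$ and $v$ so that $F=L'\cdot(L\circ\delta)-L\cdot(L'\circ\delta)$. Both $L$ and $L\circ\delta$ vanish at $x$. Hence $dF_x$ is proportional to $L$, and (b) follows from $dF_x=P(x)\,dQ_x$.
\end{proof}

\subsection{Arrangements of corank $p+2$}

The first family consists of $p+5$ lines in a projective plane.

\begin{proposition}\label{prop:p+2}
For every prime $p\ge5$ there is a $p$--regular arrangement of corank $p+2$ on which $m$ times Frobenius lifts to a logarithmic vector field only if $p\mid m$.
\end{proposition}

\begin{proof}
Take $\Omega=\F_p$, put $\eta=2/(1+p)$, and consider the matrix
$$
\begin{pmatrix}
1&1&1&0&0\\
-1&0&1&1&1\\
1&0&1&0&\eta\\
-1&p&1&0&0
\end{pmatrix}.
$$
It satisfies (P1). The circuits $x=e_5-e_4$ and $x'=e_1-2e_2+e_3$ have $(u,v)=(\eta,0)$ and $(u,v)=(2,-2p)$, so both have reduced slope $\infty$. The other six circuits have the following slopes.
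$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccc}
 & e_2-e_1-e_j & e_3-e_1-2e_j & e_3-e_2-e_j\\ \hline
j=4 & -1/(1+p) & 0 & 1/(1-p)\\
j=5 & -(1+\eta)/(1+p) & -\eta & -1/(1+p)
\end{array}
$$
Modulo $p$ the two rows are $-1,0,1$ and $-3,-2,-1$. Since $p\ge5$, the only coincidence is the value $-1$, and it holds already over $\Q$. This gives (P3). Any four columns support one of $x,x'$ and one of the six other circuits, which gives (P2). By Lemma \ref{lem:regular}, we obtain a $p$--regular arrangement of corank $p+2$.

Suppose that $m$ times Frobenius lifts. The form $Q$ of Lemma \ref{lem:Q} is linear, and $Q\equiv mv\pmod p$. Part (b) at $x$ gives $Q=cv$ for some $c\in\Q$. Part (a) at $x'$ gives $-2pc=0$. Hence $Q=0$, and $p$ divides $m$.
\end{proof}

\subsection{Arrangements of corank $p+1$}

To lower the corank by one we omit a second member of the pencil, so that $Q$ becomes a quadratic form.

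\begin{proposition}\label{prop:p+1}
For every prime $p>1270$ there is a $p$--regular arrangement of corank $p+1$ on which $m$ times Frobenius lifts to a logarithmic vector field only if $p\mid m$.
\end{proposition}

\begin{proof}
Take $\Omega=\F_p\setminus\{0\}$. For integers $\beta,\gamma$ to be chosen below, consider the matrix
$$
\begin{pmatrix}
1&1&1&1&1&1&0&0\\
2&1&-2&-1&0&0&1&1\\
\beta-1&\beta-2&\beta+1&\beta+2&0&0&1&-1\\
2\gamma-4&\gamma-1&-2\gamma-4&-\gamma-1&2+2p&-2-2p&0&0
\end{pmatrix}.
$$
It satisfies (P1).

\smallskip
\emph{The circuits.} Put $(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=(2,1,-2,-1)$. For distinct $i,j\le4$ define
$$
x_{ij}=\frac{\alpha_je_i-\alpha_ie_j}{\alpha_j-\alpha_i},\qquad
x'_{ij}=\frac{e_i-e_j}{\alpha_i-\alpha_j}.
$$
The first two rows take the values $(1,0)$ on $x_{ij}$ and $(0,1)$ on $x'_{ij}$. The values of $(u,v)$ are as follows.
$$
\renewcommand{\arraystretch}{1.3}
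\begin{array}{c|cccccc}
ij&12&23&34&41&13&24\\ \hline
x_{ij}&(\beta-3,2)&(\beta-1,-2)&(\beta+3,2)&(\beta+1,-2)&(\beta,-4)&(\beta,-1)\\
x'_{ij}&(1,\gamma-3)&(-1,\gamma+1)&(1,\gamma+3)&(-1,\gamma-1)&(-\tfrac12,\gamma)&(-2,\gamma)
\end{array}
$$
There are $46$ circuits, two with two-element support and $44$ with three-element support. We single out ten of them. The first two are $x=e_5-e_6$ and $x'=e_7-e_8$, with $(u,v)=(0,4+4p)$ and $(u,v)=(2,0)$. The other eight are
\begin{align*}
z_1&=x_{12}-e_5,& z_2&=x_{23}-e_6,& z_3&=x_{34}-e_5,& z_4&=x_{41}-e_6,\\
z'_1&=x'_{12}-e_7,& z'_2&=x'_{23}-e_8,& z'_3&=x'_{34}-e_7,& z'_4&=x'_{41}-e_8.
\end{align*}
They satisfy $v(z_i)=(-1)^i\,2p$ and $u(z_i')=0$. The remaining $36$ circuits have the following reduced slopes, where $a\in\{5,6\}$ and $b\in\{7,8\}$.
\begin{itemize}
\item The four circuits supported in the first four columns have slopes $\pm1$ and $\pm\frac12$.
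\item The eight remaining circuits $x_{ij}-e_a$ have slopes
$$
\frac{\beta\pm3}{4},\quad-\frac{\beta\pm1}{4},\quad-\frac\beta6,\quad-\frac\beta2,\quad-\frac\beta3,\quad\beta .
$$
\item The eight remaining circuits $x'_{ij}-e_b$ have slopes
$$
\frac2{\gamma\pm3},\quad-\frac2{\gamma\pm1},\quad-\frac3{2\gamma},\quad\frac1{2\gamma},\quad-\frac3\gamma,\quad-\frac1\gamma .
$$
\item The sixteen circuits $e_i-e_a-\alpha_ie_b$ have slopes $\dfrac{\beta+c}{\alpha_i(\gamma+c')}$. For each $i$, the four pairs $(c,c')$ that occur are distinct elements of $\{\pm1,\pm3\}^2$.
\end{itemize}

\smallskip
\emph{The choice of $\beta$ and $\gamma$.} These $36$ expressions are pairwise distinct as rational functions of $\beta,\gamma$ over $\F_p$. Equality of two of them is a nontrivial equation of degree at most $2$, so it has at most $2p$ solutions in $\F_p^2$. We also exclude the pairs in which $\beta$ or $\gamma$ lies in $\{0,\pm1,\pm3\}$. Altogether at most $\binom{36}{2}\cdot2p+10p=1270p<p^2$ pairs are excluded. We may therefore choose $\beta,\gamma$ so that the $36$ reduced slopes are distinct elements of $\Omega$, while the ten special circuits have reduced slope $0$ or $\infty$.

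Condition (P3) is then clear. The last four columns support $x$ and $x'$, whose reduced slopes differ. Any other four columns support one of the $36$ circuits and at least one further circuit. So (P2) holds, and Lemma \ref{lem:regular} gives a $p$--regular arrangement of corank $p+1$.

\smallskip
\emph{The obstruction.} Suppose that $m$ times Frobenius lifts. Lemma \ref{lem:Q} gives a quadratic form $Q\equiv m\,uv\pmod p$ that vanishes at all $z_i$ and $z_i'$. Moreover $dQ_x$ is a multiple of $u$, and $dQ_{x'}$ is a multiple of $v$.

Since $d(uv)_x=v(x)u$, there is $\mu\in\Q$ such that $G=Q-\mu uv$ satisfies $dG_x=0$. The differential $dG_{x'}$ is a multiple of $v$. It vanishes on $x$, because $dG_{x'}(x)=dG_x(x')$. As $v(x)\ne0$, we get $dG_{x'}=0$. Thus $G$ descends to $(Y\otimes\Q)/\langle x,x'\rangle$, which we identify with $\Q^4$ through the first four coordinates. Reading indices modulo $4$, we have
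\begin{equation}\label{eq:values}
G(x'_{i,i+1})=0,\qquad G(x_{i,i+1})=-\mu\,u(z_i)v(z_i).
\end{equation}

Every quadratic form $G$ on $\Q^4$ satisfies
$$
\Bigl(\frac1{\alpha_i}-\frac1{\alpha_j}\Bigr)G(x_{ij})-(\alpha_j-\alpha_i)\,G(x'_{ij})
=\frac{G(e_i)}{\alpha_i}-\frac{G(e_j)}{\alpha_j},
$$
as one sees by expanding the left hand side. Sum this over $ij=12,23,34,41$. The right hand sides cancel, and \eqref{eq:values} gives
$$
0=2p\mu\Bigl(-\tfrac12(\beta-3)-\tfrac32(\beta-1)+\tfrac12(\beta+3)+\tfrac32(\beta+1)\Bigr)=12p\mu .
$$
Hence $\mu=0$ and $dQ_x=0$. But $dQ_x\equiv4m\,u\pmod p$, so $p$ divides $m$.
\end{proof}

\section{Exponents and Prym--Tyurin maps}\label{sec:exponents}

\subsection{Minimal classes}

Put $h(2)=4$ and $h(3)=6$. Put $h(p)=p+2$ for $5\le p<1270$, and $h(p)=p+1$ for $p>1270$. In all cases $p<h(p)\le2p$.

\begin{proposition}\label{prop:curves}
If $h=h(p)$, then $p$ divides $U_{h-1}(h)$.
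\end{proposition}

\begin{proof}
For $p\ge5$, combine Theorem \ref{thm:lift} with Proposition \ref{prop:p+2} or \ref{prop:p+1}.

For $p=2,3$, let $(w_s)$ be the positive roots of the lattice $A_{2p}$. They realize the graphic matroid of the complete graph $K_{2p+1}$, and they define through \eqref{eq:Y} a $p$--regular arrangement of corank $2p$. In our notation, \cite[Theorem 1.5]{ES} says the following: if elements $b_s$ of the group algebra over $\F_p$ of $(\Z^S/M)\otimes\F_p$ satisfy $\sum_s(t_s-1)b_s\otimes w_s=0$, then $b_s(1)=0$ for all $s$. Applying this to the image of \eqref{eq:solution} gives $p\mid m$.
\end{proof}

The level may always be replaced by a multiple. If $4\mid n$, the divisor of the Riemann theta function descends to $\cX_g(n)$. In particular $U_k(g)$ divides $k!$.

\begin{theorem}\label{thm:all}
If $p\le k<g$ and $g\ge h(p)$, then $p$ divides $U_k(g)$.
\end{theorem}

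\begin{proof}
Put $h=h(p)$, $m=U_k(g)$ and $j=\min(k,h-1)$. Then $p\le j\le h-1$ and $0\le k-j\le g-h$. Take a cycle of class $m\theta_k$ on $\cX_g(n)$, with $4\mid n$, and fix an elliptic curve $E$ with a level $n$ structure. Pull the cycle back along the morphism of smooth varieties
$$
\cX_h(n)\times E^{k-j}\times\{0\}\ \subset\ \cX_h(n)\times E^{g-h}\longrightarrow\cX_g(n),
$$
and push it forward to $\cX_h(n)$. The resulting cycle has class $m\theta_j$ on the fibers. Intersecting it $h-1-j$ times with the theta divisor shows that
$$
\frac{(h-1)!}{j!}\,m\,\theta_{h-1}
$$
is universally algebraic in dimension $h$. The factor $(h-1)!/j!$ is prime to $p$, because $p\le j\le h-1<2p$. Proposition \ref{prop:curves} now gives $p\mid m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A prime that divides $U_k(g)$ divides $k!$, so it is at most $k$. Conversely, let $p\le k<g$ and $g\ge6$. Then $g\ge h(p)$ unless $p=k=g-1<1270$, and Theorem \ref{thm:all} applies.
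\end{proof}

\subsection{Prym--Tyurin maps}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
After shrinking $T$, we may assume that $\rho$ is finite and \'etale over a dense open subset of $\cA_g(n)$. Push the family of Abel--Prym curves forward to the universal family over this subset, and take the closure in $\cX_g(n)$. This is a cycle of class $(\deg\rho)\,m\,\theta_{g-1}$ on the fibers. Hence $U_{g-1}(g)$ divides $m\deg\rho$, and the first assertion follows from Theorem \ref{thm:main}.

By the congruence subgroup property of $\operatorname{Sp}_{2g}(\Z)$ \cite{BMS}, every connected unbranched covering of $\cA_g(n)$ of finite degree is dominated by some $\cA_g(n')$. If $\rho$ is birational to such a covering, pulling the family back gives a Prym--Tyurin map of exponent $m$ and degree $1$ to $\cA_g(n')$. The first assertion then shows that $p$ divides $m$.
\end{proof}

\begin{remark}
Theorem \ref{thm:maps} cannot be extended to any prime $p\ge g$. Over the function field of $\cA_g(4)$, the intersection of $g-1$ general members of $|3\Theta|$ through the origin is a smooth pointed curve. By Welters' criterion and the Lefschetz theorem \cite[\S12.2]{BL}, it gives a Prym--Tyurin map of degree $1$ and exponent $3^{g-1}(g-1)!$. For $g\ge6$, all prime factors of this number are smaller than $g$.
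\end{remark}

\begin{remark}
The cycle enters the proof only through its cohomology class on a smooth compactification of $\cX_g(n)$. So Theorem \ref{thm:all} also shows that the global invariant cycle theorem for this family fails with coefficients in $\Z_{(p)}$, at every level. Other failures of the invariant cycle theorem over $\Z$ were found by Arapura, Greer and Zhang \cite{AGZ}.
\end{remark}

\end{document}
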